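\documentclass[12pt]{article}
\usepackage[letterpaper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{corollary}{Corollary}

\newcommand{\eps}{\epsilon}
\newcommand{\Ot}{O_{\mathrm t}}
\newcommand{\vol}{\mathfrak m}
\newcommand{\G}{\mathcal G}
\newcommand{\Av}{\operatorname{Av}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The lifetime of slow manifolds in nearly-periodic Hamiltonian systems with Anosov slow dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
J. W. Burby and E. Hirvijoki showed that a sign-definite adiabatic invariant holds trajectories near an elliptic slow manifold for longer than any power of the timescale ratio $1/\eps$. We determine when this confinement ends, for analytic systems with one fast degree of freedom and Anosov slow dynamics. For almost every analytic coupling and all small $\eps$, all but a vanishing fraction of the trajectories that start near the slow manifold leave it at time $e^{2a_*/\eps}$, up to powers of $\eps$. The constant $a_*$ is read off from the slow flow in complex time. For polynomially weak coupling, the escape time is asymptotically distributed as the exit time of a diffusion whose coefficient is given by the Landau--Teller formula. For a particle on a hyperbolic surface that carries a stiff oscillator, we obtain an exponential escape law with an explicit rate, prefactor included.
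\end{abstract}

\tableofcontents

\section{Introduction}

A model obtained by restricting a system to an elliptic slow manifold can be trusted only while the suppressed oscillations stay small. Kruskal \cite{Kruskal} constructed an adiabatic invariant to all orders for nearly-periodic Hamiltonian systems. Following a proposal of MacKay \cite{MacKay}, Burby and Hirvijoki \cite{BH} used it as a Lyapunov function, and their \emph{free-action principle} gives normal stability for times $\eps^{-k}$, for every $k$. In analytic systems, Neishtadt's method \cite{Neishtadt} gives exponentially accurate slow manifolds \cite{GL,KW} and, with one fast degree of freedom, stability for times $e^{c/\eps}$. Treschev \cite{Treschev} related the constant $c$ to the averaged flow in complex time. All of these results bound the lifetime of a slow manifold from below. They do not say whether the reduced model ever fails, when it fails, or for how many trajectories.

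The answer must depend on the slow dynamics. If these are integrable and non-degenerate, most trajectories keep their action forever \cite{Arnold}. If they are chaotic, a heuristic argument in the tradition of Jeans, Landau and Teller \cite{LT}, and Chirikov \cite{Chirikov} predicts the opposite. The action should receive kicks of size $e^{-a/\eps}$, where $a$ is the distance to the nearest singularity in complex time, and these kicks should add up like a random walk. The lifetime would then be $e^{2a/\eps}$, the square of the time that a normal form guarantees. Hodson and Jarzynski \cite{HJ} give a formal derivation of the corresponding Fokker--Planck equation for rapidly driven systems.

Rigorous work has reached separate parts of this picture. Benettin, Carati, and Gallavotti \cite{BCG} treated the Landau--Teller approximation for a single collision. Drifting orbits exist for generic analytic a priori chaotic maps \cite{GT}, and a recent preprint \cite{Gulkanov} obtains them in generic analytic nearly-integrable systems. These are existence statements, without estimates of time or measure. Diffusion limits are known for specially selected initial conditions in the three-body problem \cite{CG,GKMR}. Closest to our subject are the diffusion limits of Dolgopyat \cite{DolgAv} and Dolgopyat and Liverani \cite{DL}, which hold for smoothly distributed initial conditions, but for perturbations of a fixed system. In the adiabatic problem the unperturbed system contains the frequency $1/\eps$, and the effective coupling is exponentially smaller than the nominal one. It is not even clear that the effective coupling is non-zero.

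In this Article, we prove the random-walk prediction for the lifetime when the slow dynamics are Anosov. Theorem \ref{thm:typical} starts from an analytic system with one fast degree of freedom and adds a Gaussian random analytic coupling that does not depend on $\eps$. Almost surely, for all small $\eps$, the time $\tau_b$ needed to reach a fixed action $b$ from the vicinity of the slow manifold satisfies
\[
\eps^{C}e^{2a_*/\eps}\le\tau_b\le\eps^{-C}e^{2a_*/\eps}
\]
for all but a vanishing fraction of initial conditions, measured by Liouville volume. The proof rests on Theorem \ref{thm:diffusion}, a deterministic result that identifies the asymptotic law of $\tau_b$ when the coupling is a fixed high power of $\eps$. Corollary \ref{cor:surface} gives an example with no randomness in the Hamiltonian, in which every constant is explicit. We know of no earlier proof that an all-orders adiabatic invariant of an analytic Hamiltonian system is lost by most trajectories.

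The argument has three parts. Section \ref{sec:nf} constructs a normal form whose remainder has the sharp exponential size. Sections \ref{sec:corr} and \ref{sec:diff} follow the action for exponentially long times by the perturbed test function method \cite{PSV}. Our correctors are distributions, and we control them with the microlocal approach to Anosov flows \cite{FS,DZ}. Section \ref{sec:typ} bounds the diffusion coefficient from below, using couplings that become Gaussian wave packets after a shift in complex time.

\subsection{Notational conventions}
The parameter $\eps$ is small and positive, and $C,c>0$ denote constants independent of $\eps$. An $\eps$-dependent family $F$ of smooth objects on a compact set is \textbf{tempered} if for each $k$ there is an exponent $C_k$ with $\|F\|_{C^k}=O(\eps^{-C_k})$, uniformly in any auxiliary parameters. We write $F=\Ot(\beta)$ when $F/\beta$ is tempered. When we say that an exponent is independent of some quantity, multiplicative constants and the threshold for $\eps$ may still depend on it.

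Vector fields act on functions as derivations, and $\iota_{X_H}\Omega=dH$. Time is always slow time. The words stable and unstable refer to the strong foliations. We put $\langle k\rangle=(1+|k|^2)^{1/2}$.

\section{Nearly-periodic systems with Anosov slow dynamics}

This Section fixes the class of systems and recalls the facts about Anosov flows that we need.

Let $(P,\sigma)$ be a real-analytic exact symplectic manifold. On $M=P\times\mathbb C\ni(w,z)$, with $z=x+iy$, put
\[
\Omega=\sigma+\eps\,dx\wedge dy,\qquad I=\tfrac12|z|^2,\qquad \Phi_\theta(w,z)=(w,e^{-i\theta}z).
\]
Let $R$ generate $\Phi_\theta$, so that $X_I=R/\eps$. The $n^{\rm th}$ \textbf{harmonic} $F_n$ of a tensor $F$ is the $n^{\rm th}$ Fourier coefficient of $\theta\mapsto\Phi_\theta^*F$. For a function we write $F_1=\bar z\,F^\sharp(w,I)$. We study real-analytic Hamiltonians
\begin{equation}\label{eq:H}
H=H_0(w,I)+\eps H_1(w,z,\eps),\qquad \partial_IH_0>0,
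\end{equation}
on a fixed energy surface $H=E$.

\begin{definition}
Suppose that the equation $H_0(w,I)=E$ is solved by $I=E-h(w)$. We call $h$ the \textbf{slow Hamiltonian}. The system has \textbf{Anosov slow dynamics} over $[0,b]$ if $E-h$ is a proper submersion over a neighborhood of $[0,b]$, its levels $N_I=\{h=E-I\}$ are connected, and $X_h$ is Anosov on each of them. The \textbf{escape time} $\tau_b$ of a trajectory is the first time at which $I=b$.
\end{definition}

\begin{remark}
The field $\eps X_H$ is a nearly-periodic Hamiltonian system on a barely-symplectic manifold in the sense of \cite{BH}. Its slow manifolds of all orders lie within $O(\eps)$ of $\{z=0\}$. Its reduced adiabatic invariant is $I+O(\eps)$, so the free-action principle applies. The flow of $X_h$ on $N_I$ is the averaged flow at action $I$, with time rescaled to make the fast frequency $1/\eps$.
\end{remark}

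We assume Anosov slow dynamics from now on. We work in a small neighborhood of $\{0\le E-h\le b,\ I\le b\}$, which we shrink finitely many times without comment. A fixed projection identifies each $N_I$, and each nearby hypersurface, with one closed manifold $N$.

\begin{definition}
An \textbf{admissible pair} is a tempered family $(X,\vol)$, consisting of a vector field on $N$ and an invariant probability volume, that converges in $C^3$ as $\eps\to0$ to $X_h|_{N_I}$ and its normalized Liouville volume. Dependence on $I$ is allowed, and all statements are uniform in $I$. We denote the flow of $X$ by $\varphi_t$.
\end{definition}

\begin{proposition}[Anosov, Plante]\label{prop:anosov}
For admissible pairs and small $\eps$, the following hold with uniform constants.
\begin{itemize}
\item[(a)] Unstable leaves have bounded geometry, and the backward flow contracts them exponentially with bounded distortion. The conditional densities of $\vol$ on local unstable leaves are H\"older.
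\item[(b)] Nearby unstable discs are related by a holonomy $\pi$ and a time shift $\Delta$, such that $\varphi_{\Delta(y)}y$ lies on the local stable leaf of $\pi y$. The maps $\pi^{\pm1}$, their Jacobians, and $\Delta$ are H\"older.
\item[(c)] Given $r>0$, every unstable ball of sufficiently large radius is $r$-dense in $N$, and contains two discs as in (b) for which $\Delta$ varies by at least $c$.
\end{itemize}
\end{proposition}

\begin{proof}
Parts (a) and (b) are standard \cite{FH}. For (c), consider first the limiting flow, and let $\dim P=2n\ge4$. The form $\iota_X\vol$ is a constant multiple of $\sigma^{n-1}$, so it is exact. Let $\alpha$ be the continuous $1$-form with $\alpha(X)=1$ and kernel $E^s\oplus E^u$. Plante \cite{Plante} showed that $\alpha$ is weakly closed if the stable and unstable foliations are jointly integrable. This would give $\int\vol=\int\alpha\wedge\iota_X\vol=0$. Hence some pair of discs has non-constant $\Delta$.

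Plante also showed that a transitive Anosov flow is either a constant-time suspension or has all its unstable leaves dense. The first case is jointly integrable, so the second holds. Finally, $\Delta$ and compact pieces of leaves depend continuously on the base point and the vector field. Compactness gives (c).
\end{proof}

\section{Normal forms with sharp exponential remainders}\label{sec:nf}

We begin with a special class of systems, to which the general case will be reduced in Section \ref{sec:typ}. Our aim here is to remove the fast angle up to a remainder of the correct exponential size, losing only powers of $\eps$.

\begin{definition}\label{def:weak}
Let $a$ be a positive Lipschitz function near $[0,b]$. A \textbf{weakly-coupled system} of \textbf{width} $a$ and \textbf{order} $l$ is a real Hamiltonian
\[
H=h_\eps(w)+I+\gamma\,g_\eps(w,z)
\]
with the following two properties. First, $h_\eps$ is holomorphic and converges uniformly to $h$ on a complex neighborhood of $P$. Second, if $\psi_t$ is the flow of $Y=X_{h_\eps}$, then $(m,t)\mapsto g_\eps(\psi_tm)$ extends holomorphically, with bound $O(\eps^{-l})$, to the complex $c\eps$-neighborhood of
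\[
\{(m,it'):\ m=(w,z)\text{ real},\ |t'|\le a(E-h_\eps(w))-C\eps\}.
\]
\end{definition}

For such a system we write $g=g_\eps$ and $N_I=\{h_\eps=E-I\}$. Mollifying $a$ at scale $\eps$ and subtracting a multiple of $\eps$ gives a tempered, uniformly Lipschitz function $s=a+O(\eps)$ with $s\le a-C\eps$. We put
\[
\delta(I)=e^{-s(I)/\eps},\qquad \delta_*=\min_{[0,b]}\delta,\qquad a_*=\max_{[0,b]}a .
\]
Every derivative of $\delta$ is $\Ot(\delta)$, and $\delta$ changes by a bounded factor over distances $O(\eps)$. As functions on $M$, both $s$ and $\delta$ are evaluated at $E-h_\eps(w)$.

\begin{proposition}\label{prop:nf}
There is a $K_0$ such that for $|\gamma|\le\eps^{K_0}$ there is a smooth symplectic map $\Psi=\mathrm{id}+\Ot(\gamma)$ with $H\circ\Psi=\bar H+\mathcal R$. Here $\bar H=h_\eps+I+\Ot(\gamma)$ is $\Phi_\theta$-invariant, and
\[
\mathcal R=2\gamma\Re(\bar zA)+\Ot(\gamma^2\delta)+\Ot(\gamma\delta^2),\qquad
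A(w,I)=g^\sharp-(Y+i/\eps)\chi=\Ot(\delta)
\]
for some tempered $\chi(w,I)$. The number $K_0$ and all exponents depend only on $l$ and $\dim P$.
\end{proposition}

\begin{remark}
That complex time governs the sharp exponent is known from \cite{Treschev,Neishtadt2000}. We give a proof because we need polynomial losses, a width that varies with the action, and the leading term of the remainder.
\end{remark}

\begin{proof}
Put $G_{t,\theta}=g\circ\psi_t\circ\Phi_\theta$ and $\mathfrak D=\partial_t+\eps^{-1}\partial_\theta$. For each real $m$ we will solve
\begin{equation}\label{eq:twotime}
\mathfrak DU=\gamma X_{G_{t,\theta}}(U),\qquad t=it',\quad |t'|\le s,\quad\theta\in\mathbb R/2\pi\mathbb Z,
\end{equation}
where $U$ takes values near $m$ in the complexification of $M$.

Write $U=\exp_m u$, using the product of an analytic metric on $P$ with the flat metric on $\mathbb C$. Then \eqref{eq:twotime} reads $\mathfrak Du=\gamma F(u,t,\theta)$, where $F$ is holomorphic and $O(\eps^{-C})$ for $|u|\le c\eps$. We solve the equations for the Fourier coefficients in $\theta$,
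\[
u_n(t')=i\gamma\int_{s\operatorname{sgn}n}^{t'}e^{n(t'-t'')/\eps}\,[F(u)]_n(t'')\,dt'',\qquad\operatorname{sgn}0=0,
\]
in the Banach algebra with norm $\sum_n\sup_{t'}|u_n|$. The exponential factor is at most $1$. By Cauchy's estimates, $u\mapsto F(u)$ and each of its derivatives in $(u,m)$ are bounded by powers of $1/\eps$ on a ball of radius $c'\eps$. Thus for large $K_0$ we have a contraction, and its fixed point is $\Ot(\gamma)$ as a function of $(m,\gamma)$.

By uniqueness, $U$ is real at $t=0$ and $U(\Phi_\alpha m,t,\theta)=\Phi_\alpha U(m,t,\theta+\alpha)$. This identity controls derivatives in $\theta$, and \eqref{eq:twotime} then controls derivatives in $t$. Set $T(m)=U(m,0,0)$, so that $T\circ\Phi_\theta=\Phi_\theta\circ U(\cdot,0,\theta)$.

Consider the $2$-form and the function
\[
U(\cdot,t,\theta)^*\Omega,\qquad (h_\eps+I+\gamma G_{t,\theta})(U).
\]
Both are tempered, and both are annihilated by $\mathfrak D$. For the form, this holds because the right side of \eqref{eq:twotime} is Hamiltonian. For the function, $\mathfrak DG=X_{h_\eps+I}G$ cancels $X_G(h_\eps+I)$. Hence the $n^{\rm th}$ Fourier coefficient of either object at $t=0$ is $\delta^{|n|}$ times its value at $t=is\operatorname{sgn}n$. At $t=0$ the objects are $\Phi_\theta^*T^*\Omega$ and $\Phi_\theta^*T^*H$. We conclude that
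\begin{equation}\label{eq:harm}
(T^*\Omega)_n=\Ot(\delta^{|n|}),\qquad (T^*H)_n=\Ot(\delta^{|n|}),
\end{equation}
with rapid decay in $n$ and with derivatives in $\gamma$ included.

Next we make $T$ symplectic. If $\vartheta$ is an invariant primitive of $\Omega$, then $T^*\Omega=\Omega+d\alpha$, where
\[
\alpha=(T^*\vartheta-\vartheta)_0+\sum_{n\ne0}\frac{1}{in}\,\iota_R(T^*\Omega)_n=\Ot(\gamma).
\]
After enlarging $K_0$, Moser's method applied to $\alpha$ gives $S=\mathrm{id}+\Ot(\gamma)$ such that $\Psi=T\circ S$ is symplectic. The same method applied to the invariant part $\alpha_0$ gives an equivariant map, which differs from $S$ by $\Ot(\delta)$. So if $\bar H=(H\circ\Psi)_0$, then $\mathcal R=\Ot(\delta)$, including derivatives in $\gamma$.

Since $\mathcal R=0$ at $\gamma=0$, Taylor's formula gives $\mathcal R=\gamma\dot{\mathcal R}+\Ot(\gamma^2\delta)$. Harmonics do not mix at first order in $\gamma$, so \eqref{eq:harm} gives $\dot{\mathcal R}_n=\Ot(\delta^{|n|})$. Finally, $\partial_\gamma\Psi|_{\gamma=0}$ is a tempered symplectic vector field. By Cartan's formula, its first harmonic has a tempered Hamiltonian $\bar z\chi$. Therefore $\dot{\mathcal R}_1=g_1-(Y+i/\eps)\bar z\chi$.
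\end{proof}

\section{Correctors for Anosov flows}\label{sec:corr}

To follow the action for exponentially long times, we must solve cohomological equations over the unperturbed flow and pair the solutions with densities carried by the perturbed flow. This Section shows that both operations cost only powers of $\eps$.

\subsection{A high-frequency estimate}
Let $(X,\vol)$ be admissible, and fix a sufficiently small H\"older exponent $\alpha$. For $v\in C^1(N)$, let $\|v\|_*$ be the supremum of $|\int\phi v|$, where the integral is over an unstable leaf, $\phi$ is supported in a unit ball of that leaf, and $\|\phi\|_{C^\alpha}\le1$. Let $\mathrm{Lip}_s(v)$ be the Lipschitz constant of $v$ along stable leaves. By Proposition \ref{prop:anosov}(a), $\|v\|_{H^{-q}}\le C\|v\|_*$ for large $q$.

The next Lemma is a version of Dolgopyat's rapid-mixing argument \cite{DolgMix}; see also \cite{CL}. We prove it in order to have constants that are uniform in the flow.

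\begin{lemma}\label{lem:apriori}
There is an $\omega_0$ with the following property. If $|\omega|\ge\omega_0$, or if $\omega=0$ and $\int v\,d\vol=0$, then
\[
\|v\|_*\le C\langle\omega\rangle^C\mathcal E,\qquad \mathcal E=\|(X+i\omega)v\|_*+\mathrm{Lip}_s(v).
\]
\end{lemma}

\begin{proof}
If $\mathcal E=0$, replace it by an arbitrary positive number. For bounded $t$, integration along the flow gives
\begin{equation}\label{eq:flow}
\|e^{i\omega t}v\circ\varphi_t-v\|_*\le C\mathcal E.
\end{equation}

\noindent\underline{An almost extremal leaf} -- Let $\mathcal P_L$ be the set of probability measures, each carried by a complete unstable leaf, whose densities satisfy $|\log\varrho(y)-\log\varrho(y')|\le L\,d(y,y')^\alpha$ when $d(y,y')\le1$. Fix $L$ large. The densities proportional to $e^{-Ld(y,y_0)/2}$ belong to $\mathcal P_{L/2}$, and by bounded distortion some fixed $\varphi_{t_1}$ maps $\mathcal P_L$ into $\mathcal P_{L/2}$. If $\nu\in\mathcal P_{L/2}$ and $\phi$ is real with $\|\phi\|_{C^\alpha}\le c$, then $(1\pm\phi)\nu$ are multiples of elements of $\mathcal P_L$. This fact and a partition of unity show that $S(v)=\sup_{\nu\in\mathcal P_L}|\nu(v)|$ is a norm equivalent to $\|v\|_*$.

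Write $S=S(v)$. Push an almost maximizing measure forward by $\varphi_{t_1}$, and multiply $v$ by a unit scalar. By \eqref{eq:flow} we obtain $\nu\in\mathcal P_{L/2}$ with $\nu(v)\ge S-C\mathcal E$. The numbers $\nu((1\pm\phi)v)$ have moduli at most $S\nu(1\pm\phi)$, while their sum is at least $2S-C\mathcal E$. So each lies within $C\sqrt{S\mathcal E}$ of its bound, and
\[
|\nu(\phi(v-S))|\le C\sqrt{S\mathcal E}\,\|\phi\|_{C^\alpha}\qquad\text{for all }\phi.
\]
Take a maximal family of disjoint balls $\mathcal B_j$ in the leaf, with a fixed radius as in Proposition \ref{prop:anosov}(c). Then $\sum_j\nu(\mathcal B_j)\ge c$. Apply the last inequality to a sum of almost optimal test functions, one in each ball, with their phases aligned. We find one ball $\mathcal B$ such that
\begin{equation}\label{eq:ball}
\Big|\int\phi\,(v-S)\Big|\le C\sqrt{S\mathcal E}\,\|\phi\|_{C^\alpha}\qquad\text{whenever }\operatorname{supp}\phi\subset\mathcal B.
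\end{equation}

\noindent\underline{Comparison along holonomies} -- Let $\bar v=\int k(t)e^{i\omega t}v\circ\varphi_t\,dt$, where $k\in C_c^\infty$ and $\int k=1$. Then $\|\bar v-v\|_*\le C\mathcal E$, and
\[
\bar v(\pi y)=\bar v(\varphi_{\Delta(y)}y)+O(\mathcal E)
=e^{-i\omega\Delta(y)}\int k(t-\Delta(y))\,e^{i\omega t}v(\varphi_ty)\,dt+O(\mathcal E).
\]
Together with \eqref{eq:flow} and Proposition \ref{prop:anosov}(b), this gives
\begin{equation}\label{eq:hol}
\Big|\int\phi\,(v\circ\pi-e^{-i\omega\Delta}v)\Big|\le C\langle\omega\rangle\,\mathcal E\,\|\phi\|_{C^{\sqrt\alpha}}.
\end{equation}

\noindent\underline{Conclusion} -- Let $|\omega|\ge\omega_0$. Use the two discs in $\mathcal B$ provided by Proposition \ref{prop:anosov}(c), and take $\phi=\chi\,(1-e^{i\omega\Delta})$, where the cutoff $\chi\geq0$ equals $1$ on a disc on which $\Delta$ varies by $c$. Equations \eqref{eq:ball} and \eqref{eq:hol} give
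\[
S\int\chi\,|1-e^{i\omega\Delta}|^2\le C\omega^2(\sqrt{S\mathcal E}+\mathcal E).
\]
For large $\omega_0$, $e^{i\omega\Delta}$ takes the value $-1$ on that disc. Since $\Delta$ is H\"older, the integral is at least $c|\omega|^{-C}$, and the estimate follows.

Now let $\omega=0$. Every small unstable disc in $N$ is related by a holonomy to a disc in $\mathcal B$. So \eqref{eq:ball} holds on every such disc for $\phi\in C^{\sqrt\alpha}$, with an extra error $C\mathcal E$. Integrating over foliation boxes gives $S=|\int(v-S)\,d\vol|\le C(\sqrt{S\mathcal E}+\mathcal E)$.
\end{proof}

\subsection{Propagation of regularity}
We use the pseudodifferential calculus on a closed manifold, with a fixed quantization, and the following form of the sharp G\aa rding inequality \cite[Appendix E]{DZ}. Suppose $\mathsf P$ has order $j$, has non-positive principal symbol, and is microsupported where an operator $\mathsf A$ of order $(j-1)/2$ is elliptic. Then $\Re\langle\mathsf Pu,u\rangle\le C(\|\mathsf Au\|^2+\|u\|^2)$. The constant is polynomial in finitely many symbol seminorms and in the inverse of the ellipticity constant.

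If a vector field $V$ has flow $F_t$, we write $\mathbf V$ for the generator of the flow $\eta\mapsto\eta\circ DF_t$ on covectors. The next Lemma is a quantitative escape-function estimate of the kind used in \cite{FS}.

\begin{lemma}\label{lem:energy}
Let $V$ preserve a volume $\vol$ on a closed manifold, let $\kappa\ge0$ be a smooth function, and let $q_1,q_2$ be smooth positive-definite quadratic forms on covectors. Let $p\in\mathbb N$ and $0<\mu<1$. Assume that
\[
\mathbf V(q_2/q_1)\ge0\ \text{ on }\{q_1\le q_2\le2q_1\},\qquad
\tfrac j2\mathbf Vq_1\le(2\kappa-\mu)q_1\ \text{ on }\{q_2\le2q_1\}
\]
for $1\le j\le2p$. If $\partial_tu=Vu-\kappa u$, and $B$ has order $0$ and is microsupported in $\{q_2\le q_1\}$, then $\|Bu(t)\|_{H^p}\le C\|u(0)\|_{H^p}$ for all $t\ge0$. The constant is polynomial in $1/\mu$ and in finitely many $C^k$ norms of $V,\kappa,\vol^{\pm1},q_i^{\pm1}$.
\end{lemma}

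\begin{proof}
The $L^2$ norm of $u$ does not increase. Choose non-increasing cutoffs $\chi_0,\dots,\chi_{2p}\geq0$, equal to $1$ on $[0,1]$ and supported in $[0,2)$, with $\chi_{j-1}=1$ near $\operatorname{supp}\chi_j$. Let $\mathsf A_j$ quantize $a_j=q_1^{j/4}\chi_j(q_2/q_1)$. Then
\[
\Big(\frac d{dt}+\mu\Big)\|\mathsf A_ju\|^2=\langle\mathsf P_ju,u\rangle,
\]
where $\mathsf P_j$ has order $j$ and principal symbol $\mathbf Va_j^2-(2\kappa-\mu)a_j^2\le0$. The right side is therefore at most $C(\|\mathsf A_{j-1}u\|^2+\|u\|^2)$. Gr\"onwall's inequality and induction on $j$ bound $\|\mathsf A_{2p}u(t)\|$ uniformly in $t$. Finally, $\mathsf A_{2p}$ is elliptic of order $p$ on the microsupport of $B$.
\end{proof}

We will apply this Lemma to the following systems.

\begin{definition}
Regard a disc $\{I\le b+c\}$ as a polar cap of $S^2$, and extend $R$ and $I$ as the rotation field and a height function. A \textbf{product system} on $\mathcal N=N\times S^2$ consists of a vector field $V_0=X_I+R/\eps$ and a volume $\vol=\vol_I\otimes\Sigma_\eps(I)\,dI\,d\theta/2\pi$. We require that each $(X_I,\vol_I)$ is admissible, that $\Sigma_\eps\ge c$, and that $X_I$ and $\vol$ are tempered and $C^3$-convergent on $\mathcal N$.
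\end{definition}

The flow $F_t$ of $V_0$ is partially hyperbolic. It has a uniformly H\"older splitting $E^u\oplus E^{cs}$, with $E^u\subset TN$ \cite{BP}. Let $\eta^u,\eta^{cs}$ be the restrictions of a covector to the limiting bundles as $\eps\to0$. The open cones
\[
\mathcal C_+=\{|\eta^u|<2|\eta^{cs}|\},\qquad \mathcal C_-=\{|\eta^{cs}|<2|\eta^u|\}
\]
cover all non-zero covectors. We call a family of distributions $u$ \textbf{$(\pm)$-tempered} if it is $O(\eps^{-C})$ in some $H^{-q}$, and $Bu$ is tempered for each fixed $B$ microsupported in $\mathcal C_\pm$.

These classes are preserved by differential operators with tempered coefficients. Let $\Av$ denote the $\vol$-average over the levels of $I$. It takes $(+)$-tempered families to tempered functions of $I$, because $\mathcal C_+$ contains the non-zero covectors that annihilate $TN$. If $u$ is $(+)$-tempered and $\varrho$ is $(-)$-tempered, then for each large $q$
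\begin{equation}\label{eq:pair}
|\langle\varrho,u\rangle|\le\eps^{-C}\min(\|u\|_{H^{-q}},\|\varrho\|_{H^{-q}})^{1/2}.
\end{equation}
To see this, insert $1=B+(1-B)$, with the two terms microsupported in $\mathcal C_+$ and $\mathcal C_-$, and interpolate $H^q$ between $H^{-q}$ and $H^{3q}$.

\begin{lemma}\label{lem:prop}
Consider a product system.
\begin{itemize}
\item[(a)] For each $p$ and each $B$ of order $0$ microsupported in $\mathcal C_+$, we have $\|B(A\circ F_t)\|_{H^p}\le((1+t)/\eps)^C\|A\|_{H^p}$ for $t\ge0$.
\item[(b)] Let $W=\Ot(\delta)$ preserve $\vol$, and let $\kappa\ge0$ and $\varrho_0$ be tempered. The solution of $\partial_t\varrho=-(V_0+W)\varrho-\kappa\varrho$ is $(-)$-tempered, uniformly for $t\ge0$.
\end{itemize}
\end{lemma}

\begin{proof}
The bundle $E^{cs}$ is the sum of $E^s$, the line spanned by $X=X_I$, and a H\"older lift of $TS^2$. On this lift, $DF_t$ acts isometrically up to a multiple of $X$ of size $O(t)$. Let $\eta^c$ be the restriction of $\eta$ to the lift. Using adapted norms, put
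\[
q^u=\big|\eta|_{E^u}\big|^2,\qquad q^{cs}=\big|\eta|_{E^s}\big|^2+\eta(X)^2+\mu^2|\eta^c|^2.
\]
Both forms are rotation-invariant. In time $t\ge0$, the flow of $\mathbf V_0$ multiplies $q^u$ by at least $e^{ct}$ and $q^{cs}$ by at most $e^{C\mu t}$.

Approximate both forms to within $\mu^{10}|\eta|^2$ by smooth, rotation-invariant, positive-definite forms. Then average them along the flow over one unit of time, keeping their names. By H\"older continuity, the new forms have $C^k$ norms at most $(\mu\eps)^{-C_k}$. They satisfy
\[
\mathbf V_0q^u\ge cq^u-C\mu^{10}|\eta|^2,\qquad \mathbf V_0q^{cs}\le C\mu q^{cs}+C\mu^{10}|\eta|^2.
\]
Below, each inequality is used only where the form in question is at least $c\mu^5|\eta|^2$, so the error terms can be absorbed.

For (a), apply Lemma \ref{lem:energy} with $q_1=q^{cs}$, $q_2=\mu^3q^u$, the constant $\kappa=C_p\mu$, and $\mu=c/(1+t)$. Then $\mathcal C_+\subset\{q_2\le q_1\}$, and $e^{\kappa t}$ is bounded. For (b), apply it to $-(V_0+W)$ with $q_1=q^u$, $q_2=\mu^3q^{cs}$, and a small fixed $\mu$. The hypotheses hold with a fixed margin for $-V_0$, and they survive because $W$ is exponentially small.
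\end{proof}

\subsection{Correctors and the power spectrum}
An improper time integral below means the limit, in the sense of distributions, of integrals with a smooth cutoff at time $2^j$.

\begin{proposition}\label{prop:corr}
\begin{itemize}
\item[(a)] Let $(X,\vol)$ be admissible and $A\in C^\infty(N)$. Let $|\omega|\ge\omega_0$, or let $\omega=0$ and $\int A\,d\vol=0$. Then $\G_\omega A=\int_0^\infty e^{i\omega t}A\circ\varphi_t\,dt$ converges, solves $(X+i\omega)\G_\omega A=-A$, and satisfies $\|\G_\omega A\|_{H^{-q}}\le C\langle\omega\rangle^C\|A\|_{C^1}$.
\item[(b)] For a product system and $A\in C^\infty(\mathcal N)$ with $\Av A=0$, the distribution $\G A=\sum_n\G_{n/\eps}A_n$ solves $V_0\G A=-A$. For each $p$ and each $B$ microsupported in $\mathcal C_+$, there are $k$ and $C$ with
\[
\|\G A\|_{H^{-q}}+\|B\G A\|_{H^p}\le\eps^{-C}\|A\|_{C^k}.
\]
The same bound holds on $N$ for $\G_\omega$ when $\omega$ is comparable to $1/\eps$.
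\end{itemize}
\end{proposition}

\begin{proof}
Decompose the integral dyadically. For $\chi\in C_c^\infty(0,\infty)$ and $T\ge1$, let $v_\chi=\int\chi(t/T)e^{i\omega t}A\circ\varphi_t\,dt$. Then
\[
(X+i\omega)v_\chi=-T^{-1}v_{\chi'},\qquad \mathrm{Lip}_s(v_\chi)\le Ce^{-cT}\|A\|_{C^1},\qquad\|v_\chi\|_*\le CT\|A\|_{C^0}.
\]
Applying Lemma \ref{lem:apriori} $j+1$ times gives $\|v_\chi\|_*\le C_j\langle\omega\rangle^{C_j}T^{-j}\|A\|_{C^1}$. Summing over dyadic $T$ proves (a).

For (b), sum this bound over the harmonics of $A$. The piece $\int\chi(t/T)A\circ F_t\,dt$ then has $H^{-q}$ norm at most $\eps^{-C_j}T^{-j}\|A\|_{C^{k_j}}$, for every $j$. By Lemma \ref{lem:prop}(a), its image under $B$ has $H^{2p+q}$ norm at most $(T/\eps)^C\|A\|_{C^k}$, with $C$ independent of $j$. Interpolate, take $j$ large, and sum over $T$. The proof on $N$ is the same, with the sphere omitted.
\end{proof}

\begin{definition}
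The \textbf{power spectrum} of $A\in C^\infty(N)$ at frequency $\omega$ is
\[
Q(A)=2\Re\langle\G_\omega A,A\rangle=\int_{-\infty}^\infty e^{i\omega t}\langle A\circ\varphi_t,A\rangle_{L^2(\vol)}\,dt.
\]
We write $Q_I$ when $\omega=1/\eps$ and the flow is $\psi_t$ on $N_I$, with its normalized Liouville volume.
\end{definition}

The integral converges locally uniformly in $\omega$, so Bochner's theorem shows that $Q$ is a non-negative Hermitian form. It vanishes on functions $(X+i\omega)\chi$, and is therefore unchanged by adding one. Part (b) of the next Lemma is a quantitative converse, in the spirit of \cite{Guillarmou,GoLe}.

\begin{lemma}\label{lem:Q}
Let $\omega,\omega'$ be comparable to $1/\eps$. There are $k$ and $C$ such that the following hold when $\|A\|_{C^k}\le1$.
\begin{itemize}
\item[(a)] If $Q,Q'$ belong to nearby admissible pairs and to the frequencies $\omega,\omega'$, then
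\[
|Q(A)-Q'(A)|\le\eps^{-C}\big(\|X-X'\|_{C^k}+\|\vol-\vol'\|_{C^k}+|\omega-\omega'|\big).
\]
\item[(b)] There is a function $u$ with $\|u\|_{C^1}\le\eps^{-C}$ and $\|(X+i\omega)u+A\|_{C^0}\le\eps^{-C}Q(A)^{1/4}$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $u_+=\G_\omega A$ and $u_-=\int_{-\infty}^0e^{i\omega t}A\circ\varphi_t\,dt$, so that $(X+i\omega)u_-=A$. By time reversal, $u_-$ obeys the bounds of Proposition \ref{prop:corr} in the cone $\{|\eta^s|<2|\eta^{cu}|\}$. This cone and $\mathcal C_+$ cover all non-zero covectors. Hence derivatives of $u_+$ can be paired with $u_-$, at polynomial cost.

For (a), use the inner product of $\vol'$ and the primed solution $u_-'$. Integration by parts gives
\[
\langle u_+,A\rangle'-\langle A,u_-'\rangle'=-\big\langle(X'-X+i\omega'-i\omega)u_+,u_-'\big\rangle'.
\]
Here $2\Re\langle A,u_-'\rangle'=Q'(A)$, while $2\Re\langle u_+,A\rangle'$ differs from $Q(A)$ by at most $\eps^{-C}\|\vol-\vol'\|_{C^k}$.

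For (b), the Hermitian form associated with $Q$ is $(A,A')\mapsto\langle u_++u_-,A'\rangle$. The Cauchy--Schwarz inequality and the bound $Q(A')\le\eps^{-C}\|A'\|_{H^q}^2$ give $\|u_++u_-\|_{H^{-q}}\le\eps^{-C}Q(A)^{1/2}$. Choose $1=B+(1-B)$ subordinate to the two cones, and set
\[
u=Bu_+-(1-B)u_-=u_+-(1-B)(u_++u_-).
\]
The first expression bounds $u$ by $\eps^{-C}$ in a high Sobolev norm. The second bounds $(X+i\omega)u+A$ by $\eps^{-C}Q(A)^{1/2}$ in $H^{-q-1}$. Interpolation finishes the proof.
\end{proof}

\section{Diffusion of the action in weakly-coupled systems}\label{sec:diff}

We can now compare the escape time with the exit time of a one-dimensional diffusion.

\begin{definition}
Let $\Sigma(I)$ be the Liouville volume of $N_I$. The \textbf{Landau--Teller diffusion} of a weakly-coupled system is the diffusion on $I\ge0$ with generator
\begin{equation}\label{eq:gen}
\mathcal L=\frac1\Sigma\frac{d}{dI}\,\Sigma D\frac{d}{dI},\qquad D(I)=\frac{2\gamma^2I}{\eps^2}\,Q_I\big(g^\sharp(\cdot,I)\big).
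\end{equation}
\end{definition}

The regular solution of $\mathcal L\phi_\lambda=\lambda\phi_\lambda$ with $\phi_\lambda(0)=1$ is
\begin{equation}\label{eq:series}
\phi_\lambda=\sum_{j\ge0}\lambda^j\phi^{(j)},\qquad \phi^{(0)}=1,\qquad
\phi^{(j+1)}(I)=\int_0^I\frac{dI'}{\Sigma D}\int_0^{I'}\Sigma\,\phi^{(j)}.
\end{equation}
The time that the diffusion takes to go from $0$ to $b$ has Laplace transform $1/\phi_\lambda(b)$ and mean $\mathcal T=\phi^{(1)}(b)$. Since $\phi_\lambda$ is increasing, $1+\lambda\mathcal T\le\phi_\lambda(b)\le e^{\lambda\mathcal T}$.

\begin{theorem}[Diffusion law]\label{thm:diffusion}
For each $l$ there is a $K_1=K_1(h,b,l)$ with the following property. Consider a weakly-coupled system of width $a$ and order $l$, with $\gamma=\eps^K$ and $K\ge K_1$. Assume that, for small $\eps$,
\begin{equation}\label{eq:nondeg}
Q_I(g^\sharp)\ge\eps^le^{-2a(I)/\eps}\qquad\text{for }0\le I\le b+c.
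\end{equation}
Let the initial condition have a probability density $\varrho_0$ with respect to Liouville measure on $H=E$.
\begin{itemize}
\item[(1)] For each $L$ there is a $C$ such that, if $\varrho_0\le\eps^{-L}$ is supported in $\{I\le2\eps\}$ and $\eps$ is small, then $\eps^C\le e^{-2a_*/\eps}\tau_b\le\eps^{-C}$ with probability at least $1-\eps^L$. The same holds for $\tau_{b+O(\eps)}$.
\item[(2)] If $\varrho_0$ is tempered and supported in $\{I\le\gamma\}$, then
\[
\sup_{\lambda>0}\big|\mathbb E\,e^{-\lambda\tau_b}-1/\phi_\lambda(b)\big|\to0\qquad\text{as }\eps\to0.
\]
\item[(3)] If, in the setting of (2), the maximum of $a$ over $[0,b]$ is attained at a single point $I_*>0$, then $\mathbb P(\tau_b>t\mathcal T)\to e^{-t}$ for each $t\ge0$.
\end{itemize}
\end{theorem}

The proof uses a reduction to perturbed product systems, followed by an exit-time estimate for those systems. If $W$ preserves the volume of a product system, then $\Av(WI)=0$, because $\int W\phi(I)\,d\vol=0$ for every $\phi$. We may therefore define
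\[
D_\eps=\Av\big(WI\cdot\G(WI)\big).
\]
If $W=\Ot(\delta)$, then $D_\eps/\delta^2$ is tempered by Proposition \ref{prop:corr}. It vanishes at $I=0$, so $D_\eps=\Ot(I\delta^2)$.

\begin{lemma}\label{lem:reduce}
Let $\gamma=\eps^K$ with $K$ large. On $\{H=E,\ I\le b+c\}$, the flow of a weakly-coupled system is equivalent to that of $V_0+W$, where $(V_0,\vol)$ is a product system and $W=\Ot(\gamma\delta)$ preserves $\vol$. The equivalence is tempered, changes $z$ by $\Ot(\gamma)$, and changes time by a factor $1+\Ot(\gamma)$. Moreover,
\[
\Sigma_\eps=\Sigma+\Ot(\gamma),\qquad D\le\eps^{-C}I\gamma^2\delta^2,\qquad |D_\eps-D|\le\eps^{-C}I\gamma^3\delta^2 .
\]
All exponents are independent of $K$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:nf}, and cut $\mathcal R$ off beyond $I=b+2c$. The surfaces $\bar H+\mathcal R=E$ and $\bar H=E$ are graphs over $N\times\{\text{disc}\}$, on which $E-h_\eps=I+\Ot(\gamma)$. Project their Hamiltonian vector fields and Liouville volumes to this base, obtaining $(V_1,\vol_1)$ and $(\bar V,\bar\vol)$. The two pairs differ by $\Ot(\gamma\delta)$. Put
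\[
V_0=\bar V/\partial_I\bar H,\qquad \vol=(\partial_I\bar H)\,\bar\vol,\qquad W=(\vol_1/\vol)V_1-V_0 .
\]
Then $V_0$ has the form $X_I+R/\eps$, and both $V_0$ and $W$ preserve $\vol$. Also $(X_I,\vol_I)$ is within $\Ot(\gamma)$ of $Y|_{N_I}$ and its normalized volume. Near the edge of the disc $W=0$. There we reparametrize the family $(X_I,\vol_I)$ to make it constant in $I$, and extend it to $S^2$.

Since $V_1I=-R\mathcal R/\eps$, we have
\[
WI=-\frac{2\gamma}\eps\Re(i\bar zA)+\Ot(\gamma^2\delta),
\]
and the error vanishes at $z=0$. Apply Proposition \ref{prop:corr}(a) to each harmonic. This gives $D_\eps=2I(\gamma/\eps)^2Q(A)+O(\eps^{-C}I\gamma^3\delta^2)$, where $Q$ belongs to $(X_I,\vol_I)$ and the frequency $1/\eps$. By Lemma \ref{lem:Q}(a), we may replace $Q$ by $Q_I$ within the same error. Finally, $Q_I(g^\sharp)=Q_I(A)\le\eps^{-C}\delta^2$.
\end{proof}

\begin{proposition}\label{prop:exit}
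Let $(V_0,\vol)$ be a product system, let $W=\Ot(\delta)$ preserve $\vol$, and suppose $D_\eps\ge\eps^CI\delta^2$ on $[0,b+c]$. Define $\mathcal L_\eps$ and $\phi^\eps_\lambda$ as in \eqref{eq:gen} and \eqref{eq:series}, using $\Sigma_\eps$ and $D_\eps$. Let $\varrho_0$ be a tempered probability density supported in $\{I\le b/2\}$. Then, for each $L$, the flow of $V=V_0+W$ satisfies
\[
\mathbb E\,e^{-\lambda\tau_b}=\langle\varrho_0,\phi_\lambda^\eps\rangle/\phi^\eps_\lambda(b)+O(\eps^L),\qquad 0<\lambda\le\eps^{-L}\delta_*^2 .
\]
The estimate is uniform in $\lambda$ and under changes of $b$ by $O(\eps)$.
\end{proposition}

\begin{proof}
Put $\phi=\phi^\eps_\lambda/\phi^\eps_\lambda(b)$. From $\phi'=\lambda(\Sigma_\eps D_\eps)^{-1}\int_0^I\Sigma_\eps\phi$ we get $0\le\phi'/\phi\le\eps^{-C_1}$ on $[0,b+\eps]$. Let $\ell=\eps^{L+C_1+2}$. Differentiating the same identity shows that $\phi$ and $\delta^2\phi'/\lambda$ are tempered on $[0,b+4\ell]$. Cut $\phi'$ off between $b+3\ell$ and $b+4\ell$. Then $\phi$ is defined on all of $\mathcal N$, and $\phi=1+O(\eps^L)$ for $I\ge b-2\ell$.

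\medskip\noindent\underline{Killing} -- Let $b'$ be $b$ or $b-2\ell$. Let $\chi(I)$ be a tempered function that increases from $0$ to $1$ on $[b',b'+\ell]$ and is constant elsewhere. Kill trajectories at the rate
\[
\kappa=\kappa_0\chi,\qquad\kappa_0=\eps^{-C_2}\delta(b),
\]
and let $\zeta$ be the killing time. Clearly $\zeta\ge\tau_{b'}$. Crossing $[b'+\ell,b'+2\ell]$ takes a time of at least $\eps^C\ell/\delta(b)$. So for large $C_2$, a trajectory reaches $b'+2\ell$ alive with probability at most $e^{-1/\eps}$. It is therefore enough to prove the estimate with $\zeta$ in place of $\tau_b$, for both values of $b'$.

The density of survivors solves $\partial_t\varrho=-V\varrho-\kappa\varrho$. By Lemma \ref{lem:prop}(b), it is $(-)$-tempered uniformly in time. Differentiating its $L^2$ norm gives
\begin{equation}\label{eq:L2}
\int_0^\infty\|\chi\varrho_t\|_{L^2}^2\,dt\le\eps^{-C}/\kappa_0.
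\end{equation}

\noindent\underline{Correctors} -- Put
\[
u_1=\phi'\,\G(WI)=\frac\lambda\delta\cdot\frac{\delta^2\phi'}{\lambda}\,\G\Big(\frac{WI}{\delta}\Big).
\]
Then $V_0u_1=-W\phi$, and both $\delta_*u_1/\lambda$ and $Wu_1/\lambda$ are $(+)$-tempered. Since $W$ preserves $\vol$, every function $k(I)$ satisfies
\[
\int k\,Wu_1\,d\vol=-\int k'\,(WI)\,u_1\,d\vol=-\int k'\phi'D_\eps\Sigma_\eps\,dI.
\]
Thus $\Av(Wu_1)=\mathcal L_\eps\phi$. We may write $Wu_1=\mathcal L_\eps\phi+\lambda\beta$, where $\beta$ is $(+)$-tempered and $\Av\beta=0$.

Smoothly truncate $\beta$ at frequency $1/r$, where $r=e^{-c_1/\eps}$, and subtract the level average. Call the result $\beta_r$. The truncations are uniformly bounded operators of order $0$, so $\beta-\beta_r$ is $(+)$-tempered. In addition,
\[
\|\beta-\beta_r\|_{H^{-q-1}}\le\eps^{-C}r,\qquad\|\beta_r\|_{C^k}\le(\eps r)^{-C_k}.
\]
Put $u_2=\lambda\G\beta_r$ and $u=\phi+u_1+u_2$. Then
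\begin{equation}\label{eq:test}
(V-\lambda)u=(\mathcal L_\eps-\lambda)\phi+\lambda(\beta-\beta_r)+Wu_2-\lambda u_1-\lambda u_2.
\end{equation}
Pair each term with $\varrho_t$. The first is $O(\lambda\eps^{-C})$ and is supported in $\{I\ge b+3\ell\}$, where the mass of $\varrho_t$ is at most $e^{-1/\eps}$. By \eqref{eq:pair} and Proposition \ref{prop:corr}(b), the other four pairings are bounded by $\lambda\eps^{-C}$ times
\[
r^{1/2},\qquad r^{-C}\max\delta,\qquad \lambda/\delta_*,\qquad\lambda r^{-C},
\]
respectively. The exponent of $r$ does not depend on $c_1$. So for small $c_1$, all five pairings are $O(\lambda e^{-c/\eps})$, uniformly in $t$.

\medskip\noindent\underline{Integration in time} -- Integrating the derivative of $e^{-\lambda t}\langle\varrho_t,u\rangle$ now gives
\[
\langle\varrho_0,u\rangle=\int_0^\infty e^{-\lambda t}\langle\kappa\varrho_t,u\rangle\,dt+O(e^{-c/\eps}).
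\]
The left side is $\langle\varrho_0,\phi\rangle+O(e^{-c/\eps})$. On the right, $\phi$ contributes $\mathbb E\,e^{-\lambda\zeta}+O(\eps^L)$, and $u_2$ contributes at most $\kappa_0(\eps r)^{-C}$, which is exponentially small for small $c_1$.

Near the support of $\chi$, the corrector $u_1$ is $\lambda/\delta(b)$ times a $(+)$-tempered family. By \eqref{eq:pair}, Jensen's inequality, and \eqref{eq:L2}, its contribution is at most
\[
\eps^{-C}\frac{\kappa_0}{\delta(b)}\int_0^\infty\lambda e^{-\lambda t}\|\chi\varrho_t\|_{L^2}^{1/2}\,dt
\le\eps^{-C}\Big(\frac\lambda{\kappa_0}\Big)^{1/4}\le\eps^{-C}\delta_*^{1/4}.
\]
This proves the Proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:diffusion}]
By Lemma \ref{lem:reduce} and \eqref{eq:nondeg}, for large $K_1$ we have $D_\eps/D\to1$ and $\Sigma_\eps/\Sigma\to1$ uniformly. We also have
\begin{equation}\label{eq:sizes}
\eps^C\le\frac{D}{I\gamma^2\delta^2}\le\eps^{-C},\qquad \eps^C\le\gamma^2\delta_*^2\,\mathcal T\le\eps^{-C},
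\end{equation}
with $C$ independent of $K$. The lower bound on $\mathcal T$ holds because $\delta\le C\delta_*$ on some interval of length $\eps$ in $[5\eps,b]$.

(1) In the coordinates of Lemma \ref{lem:reduce}, $\varrho_0$ is at most $\eps^{-L-1}$ times a tempered probability density supported in $\{I\le4\eps\}$. The level $b$ moves by $O(\eps)$. It is therefore enough to treat such a density, with a larger $L$.

For $\lambda=\eps^{C'}\delta_*^2$ with $C'$ large, $\phi_\lambda^\eps(b)=1+O(\eps^{L+1})$. Proposition \ref{prop:exit} then gives $\mathbb P(\tau_b>1/\lambda)=O(\eps^{L+1})$. In the other direction, for $I\le4\eps$ we have
\[
\phi^\eps_\lambda(b)\ge\phi^\eps_\lambda(I)\,\lambda\int_{4\eps}^b\frac{dI'}{\Sigma_\eps D_\eps}\int_{4\eps}^{I'}\Sigma_\eps\ \ge\ \phi^\eps_\lambda(I)\,\lambda\,\eps^C\delta_*^{-2}.
\]
For $\lambda=\eps^{-C'}\delta_*^2$, the Proposition gives $\mathbb P(\tau_b<1/\lambda)\le e\,\mathbb E\,e^{-\lambda\tau_b}=O(\eps^{L+1})$.

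(2) The Laplace transform of a probability law on $[0,\infty]$ changes by $o(1)$, uniformly, when its argument is multiplied by $1+o(1)$. This disposes of the time change. It also lets us replace $\phi_\lambda^\eps(b)$ by $\phi_\lambda(b)$, because \eqref{eq:series} gives $\phi_{(1-o(1))\lambda}\le\phi^\eps_\lambda\le\phi_{(1+o(1))\lambda}$.

Suppose $\lambda\le1/(\eps\mathcal T)$. By \eqref{eq:sizes}, $(\log\phi_\lambda^\eps)'\le\eps^{-C}$ on $[0,b+\eps]$, with $C$ independent of $K$. In the new coordinates, the initial action and the displacement of the level $b$ are $O(\gamma\eps^{-C})$. For large $K_1$ they change $\phi^\eps_\lambda$ by a factor $1+o(1)$, and Proposition \ref{prop:exit} gives the claim in this range. At $\lambda=1/(\eps\mathcal T)$ both transforms are $o(1)$, so monotonicity covers larger $\lambda$.

(3) By \eqref{eq:sizes}, all but a fraction $o(1)$ of the integral defining $\mathcal T$ comes from $|I-I_*|<\mu$, for any fixed $\mu>0$. In the integral \eqref{eq:series} for $\phi^{(2)}(b)$, the values of $I'$ outside this interval thus contribute $o(\mathcal T^2)$. For $I'$ inside it, the inner integral is at most $(C\mu+o(1))\mathcal T$. Since $I_*>0$, the integral of $1/(\Sigma D)$ over the interval is at most $C\mathcal T$. Hence $\phi^{(2)}(b)=o(\mathcal T^2)$. Now
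\[
0\le\phi_\lambda(b)-1-\lambda\mathcal T\le\lambda^2\phi^{(2)}(b)\,e^{\lambda\mathcal T},
\]
so $\phi_{\lambda/\mathcal T}(b)\to1+\lambda$. The continuity theorem for Laplace transforms completes the proof.
\end{proof}

\section{The lifetime of the slow manifold in typical analytic systems}\label{sec:typ}

We return to the general system \eqref{eq:H}. This Section removes both the weak-coupling assumption and the hypothesis \eqref{eq:nondeg}, for almost every choice of one function on $P$.

Embed $P$ analytically in a torus $(\mathbb R/2\pi\mathbb Z)^d$. For $\rho>0$ and an integer $K$, consider the random function
\begin{equation}\label{eq:f}
f(w)=\Re\sum_{k\in\mathbb Z^d}\xi_k\,\langle k\rangle^{-K}e^{-\rho|k|}e^{ik\cdot w},
\end{equation}
where the $\xi_k$ are independent standard complex Gaussians. Almost surely, $f$ is holomorphic in the tube $|\Im w|<\rho$.

\begin{definition}
The \textbf{complex exit time} $a(I)$ is the least $t>0$ such that the flow of $X_h$, continued to time $it$, carries some point of $\{h=E-I\}$ to $|\Im w|=\rho$.
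\end{definition}

For small $\rho$, the quantity $|\Im w|$ increases along these complex orbits at a rate bounded below. Thus $a$ is Lipschitz, and $a(I)=\rho/\max_{N_I}|X_h|+O(\rho^3)$.

\begin{theorem}[Sharp lifetime]\label{thm:typical}
Suppose \eqref{eq:H} has Anosov slow dynamics over $[0,b]$. Let $\rho$ be sufficiently small, let $K$ be sufficiently large, and let $a_*$ be the maximum of the complex exit time over $[0,b]$. For almost every $f$ in \eqref{eq:f}, the Hamiltonian
\[
H^f=H_0(w,I)+\eps\big(H_1(w,z,\eps)+xf(w)\big)
\]
has the following property. For each $L$ there are $C$ and $\eps_0>0$ such that, for every $0<\eps<\eps_0$ and every probability measure on $\{H^f=E,\ I\le\eps\}$ with Liouville density at most $\eps^{-L}$,
\[
\mathbb P\big(\eps^Ce^{2a_*/\eps}\le\tau_b\le\eps^{-C}e^{2a_*/\eps}\big)\ge1-\eps^L.
\]
\end{theorem}

\begin{remark}
The function $f$ is drawn once, and $\mathbb P$ refers only to the initial condition. One may take the uniform distribution on the part of the energy surface within $\eps^{j+1}$ of a slow manifold of order $j$. These are the initial conditions considered in the free-action principle of \cite{BH}. The proof is unchanged if $f$ is multiplied by any fixed non-zero constant, however small.
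\end{remark}

The proof needs three Lemmas. Almost surely $\sup_k|\xi_k|/\langle k\rangle$ is finite, so we may fix a bound for it. For $2^{-j-1}<\eps\le2^{-j}$, write $f=f_{\rm lo}+f_{\rm hi}$, where $f_{\rm lo}$ contains the modes $|k|\le c_02^j$ and $c_0=1/(4\sup|X_h|)$. Put $\gamma=\eps^{K-d-6}$.

\begin{lemma}\label{lem:avg}
There are an analytic symplectic map $\Psi=(w+O(\eps^2),z+O(\eps))$ and functions $h_\eps=h+O(\eps)$, $\varpi(w,I)$, and $g_{\rm lo}=O(1)$, all independent of $f_{\rm hi}$, such that
\[
H^f\circ\Psi-E=\varpi\cdot(h_\eps+I+\gamma g-E),\qquad
g=g_{\rm lo}+\frac{\eps}{\gamma}\,\frac{(xf_{\rm hi})\circ\Psi}{\varpi}.
\]
The function $\varpi$ is positive at real points, and $\varpi^{\pm1}$ are bounded in $C^1$. The estimates hold for $|\Im w|\le\rho-\eps$ and for $(x,y)$ in a fixed complex neighborhood of the disc, and the one for $h_\eps$ holds in $C^4$. They persist for $\eps$ in a complex $c2^{-j}$-neighborhood of its dyadic interval. The system $h_\eps+I+\gamma g$ is weakly coupled, of width $a$ and order $0$.
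\end{lemma}

\begin{proof}
On the tube, $f_{\rm lo}$ has $K-d-2$ bounded derivatives and $f_{\rm hi}=O(\eps^{K-d-1})$. We apply classical averaging to the Hamiltonian without $f_{\rm hi}$. Suppose it has been brought to the form $\bar H(w,I,\eps)+\eps^nF$, with $\bar H=H_0+O(\eps)$ and $n\geq1$. Compose it with the time-one map of the Hamiltonian
\[
\eps^{n+1}(\partial_IH_0)^{-1}R^{-1}(F-F_0),
\]
where $F_0$ is the invariant part of $F$. This map moves $w$ by $O(\eps^{n+1})$ and $z$ by $O(\eps^n)$, and it cancels $\eps^n(F-F_0)$. We recover the same form with $n+1$ in place of $n$ and one fewer bounded derivative.

After $K-d-7$ steps, the remainder is $O(\gamma)$ and five derivatives remain. Solve $\bar H=E$ for $I=E-h_\eps(w)$, and put $\varpi=(\bar H-E)/(h_\eps+I-E)$. Every step is holomorphic in $\eps$. Finally, the complex flows of $h_\eps$ and $h$ differ by $O(\eps)$. So for large $C$, the points $\psi_tm$ in Definition \ref{def:weak} satisfy $|\Im w|\le\rho-\eps$, where $g$ is bounded.
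\end{proof}

The second Lemma supplies orbits that visit a small ball only once. Fix a small $t_0>0$, less than half of the shortest period.

\begin{lemma}\label{lem:return}
For each $C_1$ there is a $C_2$ with the following property. For small $r$ and any $w_0\in N_I$, there is a point $w'$ within $C_2r$ of $w_0$ such that every unstable disc of radius $r$ in the ball $\mathcal B=B(w',C_1r)$ contains a point whose orbit avoids $\mathcal B$ for all $t\ge t_0$. The same holds for stable discs and $t\le-t_0$.
\end{lemma}

\begin{proof}
Use an adapted metric. Let $C_3$ be a large multiple of $C_1$, and let $\mathcal B'=B(w',3C_3r)$. Choose $T_0$ so that unstable discs of radius $r$ grow to radius $C_3r$ in time $T_0$. There are finitely many periodic orbits of period at most $T_0+1$, and they are hyperbolic. Hence, for $t_0\le t\le T_0$, the displacement $d(\psi_tw,w)$ is at least a constant times the distance from $w$ to these orbits. We can therefore choose $w'$ within $O(r)$ of $w_0$ so that $\psi_t\mathcal B'\cap\mathcal B'=\emptyset$ for these $t$.

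Start from an unstable disc of radius $r$ in $\mathcal B'$. None of its points is in $\mathcal B'$ during $[t_0,T_0]$. From time $T_0$ on, follow the unstable disc of radius $C_3r$ around the orbit of the center. If it never meets $\overline{\mathcal B}$, the center is the required point. Otherwise, at the first meeting it lies in $\mathcal B'$. Those of its points whose orbits meet $\mathcal B$ within time $t_0$ form a set of diameter $O(C_1r)$. So it contains a disc of radius $r$ free of such points, and we repeat the argument with that disc. The preimages of the discs obtained in this way are nested, and a point in their intersection has the required property. For stable discs, reverse time.
\end{proof}

The third Lemma finds couplings that have a large power spectrum. Choose $s$ independent of $\eps$ within each dyadic interval. On $N_I$, put $\Theta=\psi_{is(I)}$. For $F$ holomorphic in the tube, define
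\[
A[F](w)=\Big(\frac{(xF)\circ\Psi}{\varpi}\Big)^{\!\sharp}(\Theta w,I),\qquad
\|F\|^2=\sum_k|\hat F_k|^2\langle k\rangle^{2K}e^{2\rho|k|}.
\]

\begin{lemma}\label{lem:packets}
For each small $\eps$ and each $I\in[0,b+c]$, there is an $8$-dimensional complex space of functions $F$, containing only modes $|k|>c_0/\eps$, on which $Q_I(A[F])\ge\eps^{2K+C}\|F\|^2$. The exponent $C$ is independent of $K$.
\end{lemma}

\begin{proof}
\underline{A peak function} -- For small $\rho$, the map $\Theta$ is an embedding that is $C^3$-close to the inclusion. Let $w_0$ maximize $|\Im\Theta|$ on $N_I$, and put $w_*=\Theta w_0$. Write $\Im w_*=\rho'\mathbf e$ with $|\mathbf e|=1$, so that $\rho'=\rho-O(\eps)$.

Since $w_0$ also maximizes $\mathbf e\cdot\Im\Theta$, the number $\mathbf e\cdot Y(w_*)$ is real. It is close to $|Y(w_0)|$. Let $\beta$ be its reciprocal, so that $\beta\ge2c_0$, and define on $\mathbb C^d$
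\[
G(w)=-i\beta\,\mathbf e\cdot(w-w_*)-(w-w_*)\cdot(w-w_*).
\]
If $|\Im w|\le\rho'$, then $|\Im(w-w_*)|^2\le2\rho'(\rho'-\mathbf e\cdot\Im w)$. As $4\rho\le\beta$ for small $\rho$, it follows that $\Re G\le-|w-w_*|^2$ there. So $\Re G\circ\Theta$ has a non-degenerate global maximum at $w_0$. Moreover $Y(G\circ\Theta)(w_0)=-i$, which is the condition for resonance with $e^{it/\eps}$.

\medskip\noindent\underline{Wave packets} -- Let $r=\Lambda\sqrt{\eps\log(1/\eps)}$, and let $w_1\in N_I$ be within $O(r)$ of $w_0$. The complexification of $d\Theta$ is uniformly injective. Hence we can choose $G_1=G+p_1\cdot(w-w_*)+c_1$, with $|p_1|=O(r)$ and $\Re c_1=O(r^2)$, such that
\[
G_1\circ\Theta=0,\qquad d\Re(G_1\circ\Theta)=0,\qquad Y(G_1\circ\Theta)=-i\qquad\text{at }w_1.
\]
The maximum persists, so $\Re G_1(\Theta w)\le-c\,d(w,w_1)^2$.

Periodize $e^{G_1/\eps}$. Its Fourier coefficients are Gaussian integrals: with $\eta=\eps k+\beta\mathbf e$,
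\[
\hat F_k=(2\pi)^{-d}(\pi\eps)^{d/2}\exp\Big(\frac{c_1}\eps-ik\cdot w_*+\frac{(p_1-i\eta)\cdot(p_1-i\eta)}{4\eps}\Big).
\]
Since $|\eps k|+\eps k\cdot\mathbf e\le|\eta|^2/(2\beta)$, for small $\rho$ we get $|\hat F_k|e^{\rho|k|}\le\eps^{-C}e^{-|\eta|^2/(8\eps)}$. Discarding the modes $|k|\le c_0/\eps$ thus causes an exponentially small error on the tube. Call the result $F_{w_1}$. Then $\|F_{w_1}\|\le\eps^{-K-C}$, and $A[F_{w_1}]$ is tempered.

The map $\Psi$ moves $w$ by $O(\eps^2)$, so it changes $e^{G_1/\eps}$ by a factor $1+O(\eps)$. Therefore
\[
A[F_{w_1}](w)=\frac{e^{G_1(\Theta w)/\eps}}{2\varpi(\Theta w,I)}+O\big(\eps\,e^{-c\,d(w,w_1)^2/\eps}\big),
\]
where we use the lift of $\Theta w$ nearest to $w_*$. Fix $\Lambda$ large. Then $A[F_{w_1}]=O(\eps)$ outside $B(w_1,r)$. Along the orbit of $w_1$ we have $it+G_1(\Theta\psi_tw_1)=-q t^2+O(t^3)$, with $c\le\Re q\le|q|\le C$. Laplace's method gives
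\begin{equation}\label{eq:kick}
\Big|\int_{-t_0}^{t_0}e^{it/\eps}A[F_{w_1}](\psi_tw_1)\,dt\Big|\ge c\sqrt\eps.
\end{equation}

\noindent\underline{Sixteen orbits} -- Take a large constant $C_0$, and apply Lemma \ref{lem:return} with $C_1$ much larger than $C_0$. We obtain points $y_1,\dots,y_4$ on the unstable leaf of $w'$ whose forward orbits do not return to $\mathcal B$. We also obtain points $x_1,\dots,x_4$ on its stable leaf whose backward orbits do not return. We choose each quadruple to be $C_0r$-separated and within $10C_0r$ of $w'$.

Let $w_{mn}$ be the intersection of the local unstable leaf of $x_m$ with the local weak-stable leaf of $y_n$, and let $\Delta_{mn}$ be the corresponding time shift. In a chart centered at $w'$, we have $w_{mn}=x_m+y_n+o(r)$. So for $|t|\le t_0$, the orbit of $w_{mn}$ stays at distance at least $r$ from the other fifteen points. For $|t|\ge t_0$ it follows the orbit of $x_m$ or $y_n$ to within $O(C_0r)$, and so stays at distance at least $r$ from all sixteen.

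For $\alpha\in\mathbb C^{16}$, put
\[
F=\sum\alpha_{mn}F_{w_{mn}},\qquad (\mathsf M\alpha)_{mn}=\int_{-t_0}^{t_0}e^{it/\eps}A[F](\psi_tw_{mn})\,dt.
\]
The off-diagonal entries of $\mathsf M$ are $O(\eps)$. By \eqref{eq:kick}, $|\mathsf M\alpha|\ge c\sqrt\eps\,|\alpha|$.

Suppose that $|\alpha|=1$ and $Q_I(A[F])\le\eps^{C'}$, with $C'$ large. Lemma \ref{lem:Q}(b) gives a function $u$ with $\|u\|_{C^1}\le\eps^{-C}$ and $(Y+i/\eps)u=-A[F]+O(\eps)$. Integrate this equation along the orbit of $w_{mn}$, from $-T$ to $T+\Delta_{mn}$, where $T$ is a large multiple of $\log(1/\eps)$. The result is
\[
(\mathsf M\alpha)_{mn}=e^{-iT/\eps}u(\psi_{-T}x_m)-e^{i\Delta_{mn}/\eps}\,e^{iT/\eps}u(\psi_Ty_n)+O(\eps T).
\]
Thus $\mathsf M\alpha$ lies within $o(\sqrt\eps)$ of the space $\mathcal V$ of arrays of the form $p_m-e^{i\Delta_{mn}/\eps}p_n'$. This space has dimension at most $8$ and does not depend on $\alpha$. If $\mathsf M\alpha$ is orthogonal to $\mathcal V$, we have a contradiction. So $Q_I(A[F])\ge\eps^{C'}|\alpha|^2$ on $\mathsf M^{-1}\mathcal V^\perp$, which has dimension at least $8$. None of the exponents used depends on $K$.
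\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:typical}]
We verify \eqref{eq:nondeg} for the system of Lemma \ref{lem:avg}. On $N_I$,
\[
\delta\,g^\sharp\circ\Theta-g^\sharp=(Y+i/\eps)\int_0^{is}e^{it/\eps}g^\sharp\circ\psi_t\,dt.
\]
Hence $Q_I(g^\sharp)=\delta^2\mathcal Q(\eps,I)$, where
\[
\mathcal Q(\eps,I)=Q_I\Big(g_{\rm lo}^\sharp\circ\Theta+\frac\eps\gamma A[f_{\rm hi}]\Big).
\]

Fix $(\eps,I)$ and condition on $f_{\rm lo}$. Up to a constant factor, $f_{\rm hi}$ is a standard real Gaussian for the norm $\|\cdot\|$. For real $F_1,F_2$ we have $Q_I(A[F_1])+Q_I(A[F_2])\ge\frac12Q_I(A[F_1+iF_2])$. By the min-max principle, Lemma \ref{lem:packets} therefore also holds on an $8$-dimensional space of real functions. On that space,
\[
Q_I\big(\eps\gamma^{-1}A[F]\big)\ge\eps^{C_1}\|F\|^2,
\]
and $C_1$ is independent of $K$ because $\gamma=\eps^{K-d-6}$. Condition also on the component of $f_{\rm hi}$ orthogonal to this space. Since $\sqrt{Q_I}$ is a seminorm, the event $\mathcal Q\le2\eps^l$ confines the remaining eight Gaussian coordinates to a set of diameter $C\eps^{(l-C_1)/2}$. Its probability is at most $C\eps^{4(l-C_1)}$.

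Under the fixed bound on the $\xi_k$, Lemma \ref{lem:avg} and Cauchy's estimates show that $g^\sharp\circ\Theta$ and $Y|_{N_I}$ are tempered jointly in $(w,I,\eps)$ on each dyadic interval. By Lemma \ref{lem:Q}(a), $\mathcal Q$ has Lipschitz constant $\eps^{-C_2}$ in $(\eps,I)$, with $C_2$ independent of $K$. Take a net of mesh $c\eps^{l+C_2}$. The probability that the bound on the $\xi_k$ holds while $\mathcal Q<\eps^l$ somewhere over the $j^{\rm th}$ dyadic interval is at most
\[
C\,2^{-j(2l-4C_1-2C_2)}.
\]
Choose $l>2C_1+C_2$. By the Borel--Cantelli lemma, \eqref{eq:nondeg} holds almost surely for all small $\eps$, with exponent $l+1$. Since $l$ is independent of $K$, we may now require $K-d-6\ge K_1(h,b,l+1)$.

On the energy surface, the factor $\varpi$ changes time by a bounded factor and changes the Liouville density by a bounded factor. The map $\Psi$ changes $z$ by $O(\eps)$. So the initial measure is carried into $\{I\le2\eps\}$, and $\tau_b$ lies between constant multiples of the escape times to $b\pm C\eps$ for the weakly-coupled system. Theorem \ref{thm:diffusion}(1) completes the proof.
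\end{proof}

\section{Applications to a particle carrying a stiff oscillator}

We illustrate the two Theorems with natural mechanical systems.

\subsection{A variable frequency in negative curvature}
Let $P$ be an energy shell in the cotangent bundle of a closed, connected, analytic manifold of negative curvature, and let
\[
H_0=\tfrac12|p|^2+\omega(q)\,I,
\]
with $\omega$ positive and analytic. This describes a particle with one stiff transverse mode, whose action exerts a mirror force $-I\nabla\omega$. For $E>0$, the flow on $N_0$ is a time change of the geodesic flow, so it is Anosov. The Anosov property is open, so Theorem \ref{thm:typical} applies for small $b$.

If $\omega=1$, the Theorem applies for every $b<E$. For almost every coupling, most trajectories that start near the slow manifold therefore transfer any prescribed fraction $b/E<1$ of their energy to the oscillator.

\subsection{An explicit escape law on hyperbolic surfaces}
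Let $\mathcal S$ be a closed, connected surface of curvature $-1$. Let $f$ be a non-constant real Laplace eigenfunction on $\mathcal S$, with mean square $1$ and eigenvalue $\frac14+\nu^2$.

\begin{corollary}\label{cor:surface}
Fix $0<b<E$, let $K$ be large, and consider
\[
H=\tfrac12|p|^2+\tfrac12(x^2+y^2)+\eps^Kx\,f(q).
\]
For every tempered initial density on $\{H=E,\ I\le\eps^K\}$, we have $\mathbb P(\tau_b>t\,\mathcal T_\eps)\to e^{-t}$ as $\eps\to0$, where
\[
\mathcal T_\eps=\frac{v_b^3\,\eps^{2-2K}}{2\pi\cosh\pi\nu}\exp\Big(\frac{\pi}{\eps v_b}\Big),\qquad v_I=\sqrt{2(E-I)}.
\]
\end{corollary}

\begin{proof}
First we show that the system has width $a(I)=\pi/(2v_I)$. Lift $f$ to the hyperboloid model. A bounded eigenfunction is the Poisson transform of a distribution on the circle \cite{Lewis}. That is, $f(q)$ is obtained by applying a fixed distribution in $\alpha$ to $[q]_\alpha^{-1/2-i\nu}$, where $[q]_\alpha=q_0-q_1\cos\alpha-q_2\sin\alpha$. Along a geodesic of speed $v$,
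\[
q(t)=q\cosh vt+v^{-1}p\sinh vt,\qquad\text{so}\qquad\Re[q(it')]_\alpha=[q]_\alpha\cos vt'.
\]
For $q$ in a fundamental domain and $|t'|\le\pi/(2v)-\eps$, this real part is at least $c\eps$. A bound of the same form persists on a complex $c'\eps$-neighborhood. The distribution has finite order, so $f(q(t))$ is holomorphic and $O(\eps^{-l})$ there.

By the mean value property of eigenfunctions, the correlation function of $f$ on $N_I$ is the Legendre function $P_{-1/2+i\nu}(\cosh v_It)$. Its Fourier transform is classical \cite[\S7.16]{GR}:
\[
\int_{-\infty}^\infty e^{i\omega t}P_{-\frac12+i\nu}(\cosh t)\,dt
=\frac{\cosh\pi\nu}{2\pi^2}\prod_{\pm,\pm}\Gamma\Big(\frac14\pm\frac{i\omega}2\pm\frac{i\nu}2\Big)
\sim\frac{4\cosh\pi\nu}{\omega}\,e^{-\pi\omega}.
\]
Here $\cosh\pi\nu>0$, because the eigenvalue is positive. Since $g^\sharp=f/2$, we get $Q_I(g^\sharp)\sim\eps\cosh(\pi\nu)\,e^{-2a(I)/\eps}$ uniformly in $I$. This verifies \eqref{eq:nondeg}.

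The function $a$ is increasing, so Theorem \ref{thm:diffusion}(3) applies with $I_*=b$. The volume $\Sigma$ is constant, and therefore
\[
\mathcal T=\int_0^b\frac{I\,dI}{D}\sim\frac{\eps^{1-2K}}{2\cosh\pi\nu}\int_0^be^{\pi/(\eps v_I)}\,dI\sim\mathcal T_\eps.\qedhere
\]
\end{proof}

\section{Discussion}

We have shown that, when the slow dynamics are Anosov, the stability provided by the free-action principle typically ends, and that it ends for most trajectories. The lifetime is set by diffusion of the action. This accounts for the factor $2$ in the exponent. It also explains why the \emph{largest} complex exit time over $[0,b]$ appears: a trajectory must cross the level at which diffusion is slowest. In the setting of Theorem \ref{thm:diffusion}(3) the breakdown is asymptotically memoryless, so the time for which the reduced model has already worked says nothing about how long it will continue to work.

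Uniform hyperbolicity is a real restriction. Some chaos is necessary, by the KAM results recalled in the Introduction. However, guiding center motion in confinement devices usually has a mixed phase space, and our results do not cover it. We have also assumed a single fast degree of freedom. With several, resonances among the fast frequencies open other routes to instability.

Two further questions arise within the Anosov setting. Theorem \ref{thm:typical} determines the lifetime only up to powers of $\eps$, and we have not computed its prefactor. Also, the power $K$ in Corollary \ref{cor:surface} is not explicit. For stronger coupling, nonlinear effects near the complex singularity may change the Landau--Teller prefactor, and it would be of interest to find the power at which this begins.

\end{document}
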